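\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ex}{Ex}\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sub}{Sub}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Nm}{N}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\A}{\mathscr A}\newcommand{\br}{\mathscr B}\newcommand{\R}{\mathscr R}
\newcommand{\Ad}{\mathbf A}\newcommand{\K}{\mathsf K}\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
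\newcommand{\fp}{\mathfrak p}\newcommand{\fn}{\mathfrak n}\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}\newcommand{\rr}{\mathbf r}\newcommand{\ee}{\mathbf e}
\newcommand{\LL}{\mathcal L}\newcommand{\UU}{\mathcal U}\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Zero-loci of transcendental Brauer group elements]{Zero-loci of transcendental Brauer group elements on reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the rational points of bounded height at which finitely many Brauer classes vanish, on any smooth projective bi-equivariant compactification of a connected reductive group without non-trivial rational characters. The classes may be transcendental. The formula proved by Loughran, Takloo-Bighash and Tanimoto for algebraic classes on wonderful compactifications is false in this generality. We show that it holds outside an explicit thin set, and that for anticanonical heights the leading constant is the one predicted by Loughran, Rome and Sofos. We also find the asymptotic formula when no points are removed.
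\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How often does a Brauer class on a variety specialise to zero? For a quaternion algebra, this asks how many conics in a family have a rational point. Serre \cite{Ser90} gave upper bounds for families over projective space and asked whether they are sharp.

In general one takes a smooth projective variety $X$ over a number field $k$, a height $H$, a dense open subset $U$ and a finite subgroup $\br\subset\Br U$. Write $U(k)_\br$ for the set of points of $U(k)$ at which every element of $\br$ vanishes. The problem is to estimate
$$N(U,H,\br,B)=\#\{x\in U(k)_\br: H(x)\le B\}.$$
Loughran \cite{Lou18} did this for anisotropic tori. Loughran, Takloo-Bighash and Tanimoto \cite[Thms.~1.4, 4.19]{LTT20} did it for an adjoint semi-simple group in its wonderful compactification, with heights given by smooth metrics. Both papers require $\br$ to be \emph{algebraic}, that is, to vanish over $\bar k$. Otherwise the local zero-loci lack the invariance that the harmonic analysis needs \cite[Rem.~2.7]{LTT20}.

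Loughran, Rome and Sofos \cite{LRS22} later treated diagonal conics and made a general conjecture, which includes the leading constant. Further transcendental classes over $\QQ$ have been handled by Chan, Koymans and Rome \cite{CKR25} and, in sufficiently many variables, by Sofos \cite{Sof26}. See \cite{MSSW26} for certain families over split toric varieties.

Here we treat arbitrary Brauer classes on all semi-simple groups, on all anisotropic tori, and more generally on all reductive groups with anisotropic centre. We begin with two special cases.

\begin{theorem}\label{thm:matrices}
Let $n$ be even and let $H$ be the Euclidean height on $\PGL_n(\QQ)\subset\PP^{n^2-1}(\QQ)$. Consider the triples $(g_1,g_2,g_3)\in\PGL_n(\QQ)^3$ with $H(g_1)H(g_2)H(g_3)\le B$, and put $u_i=\det g_i\in\QQ^*/\QQ^{*2}$. There are $c_1,c_2>0$ for which the following hold as $B\to\infty$.
\begin{enumerate}
\item The conic $u_1x^2+u_2y^2+u_3z^2=0$ has a rational point for $\sim c_1B^{n^2}(\log B)^{1/2}$ triples.
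\item The conic $u_1x^2+u_2u_3y^2=z^2$ has a rational point for $\sim c_2B^{n^2}\log B$ triples.
\end{enumerate}
\end{theorem}

The formula of \cite{LTT20} would give $(\log B)^{1/2}$ in both cases. For $n=2$ the compactification is wonderful, so \cite[Thm.~1.4]{LTT20} becomes false if the word ``algebraic'' is deleted. The excess in (2) comes from a thin set, a phenomenon observed for another family in \cite{BLS22}.

We now state the general results. Throughout, $G\ne1$ is a connected reductive group over $k$ with no non-trivial character defined over $k$, and $X$ is a smooth projective bi-equivariant compactification of $G$. Let $D_\alpha$, for $\alpha\in\A$, be the irreducible components of $X\setminus G$, with residue maps $\partial_\alpha$. Let $L$ be a big line bundle on $X$. By Lemma \ref{lem:cone}, in $\Pic(X)_\QQ$ we have
$$-K_X=\sum_\alpha d_\alpha D_\alpha,\qquad L=\sum_\alpha l_\alpha D_\alpha,\qquad d_\alpha\ge1,\quad l_\alpha>0.$$
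For a finite subgroup $\br\subset\Br G$ put
$$a(L)=\max_\alpha\frac{d_\alpha}{l_\alpha},\qquad \A(L)=\Big\{\alpha:\frac{d_\alpha}{l_\alpha}=a(L)\Big\},\qquad m=\sum_{\alpha\in\A(L)}\frac1{|\partial_\alpha\br|}.$$
In the notation of \cite[Thm.~4.19]{LTT20} we have $m=b(L)-\Delta_X(L,\br)$.

\begin{theorem}\label{thm:main}
Let $\br\subset\Br G$ be a finite subgroup with $G(k)_\br\neq\emptyset$. There is a thin set $\Omega\subset G(k)$, empty if $\br$ is algebraic, with the following property. For every big line bundle $L$ and every height $H_L$ given by a continuous adelic metric on $L$, there is $c>0$ such that
$$\#\{\gamma\in G(k)_\br\setminus\Omega:H_L(\gamma)\le B\}\sim cB^{a(L)}(\log B)^{m-1},\qquad B\to\infty.$$
\end{theorem}

The set $\Omega$ is given in Definition \ref{def:generic}. For $L=-K_X$ we compute $c$ in Theorem \ref{thm:constant}, and find the value conjectured in \cite{LRS22}.

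To count all the points, consider the geometrically connected finite \'etale covers $\pi:U\to G$ with $U(k)_{\pi^*\br}\ne\emptyset$. Put
$$m(\pi)=\sum_{D'}\frac1{|\partial_{D'}\pi^*\br|},\qquad m^*=\max_\pi m(\pi).$$
Here $D'$ runs over the prime divisors of the normalisation of $X$ in $U$ which lie above some $D_\alpha$ with $\alpha\in\A(L)$ and are unramified over it. There is at most one $D'$ for each $\alpha$ (Lemma \ref{lem:residue}), so the maximum exists.

\begin{theorem}\label{thm:total}
In the setting of Theorem \ref{thm:main}, there is $c^*>0$ such that
$$N(G,H_L,\br,B)\sim c^*B^{a(L)}(\log B)^{m^*-1},\qquad B\to\infty.$$
\end{theorem}

We have $m^*=m$ if $\br$ is algebraic. In general $m^*>m$ can occur even when $G$ is absolutely simple, $X$ is wonderful and $L=-K_X$ (\S\ref{sec:D}). Theorem \ref{thm:total} needs the hypothesis on characters, since a factor $\log\log B$ appears for $\Gm^2$ \cite[\S1.2]{LRS22}. We give no error terms, and we do not treat classes which ramify inside $G$. For $\br=0$, $L=-K_X$ and $G$ semi-simple, Manin's conjecture is proved in the recent preprint \cite{TTT26}, which also allows one-sided compactifications.

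The proof starts from the following remark. The indicator function of the adelic zero-locus is in general not invariant under a compact open subgroup, but its restriction to $G(k)$ has another extension to the adeles which is. Adelic mixing, used as by Gorodnik, Maucourant and Oh \cite{GMO08}, then reduces the count to an adelic integral. The new extension is not a product of local functions, so this integral is not an Euler product. It is a sum of products of power residue symbols. We evaluate it by the method of linked indices of Heath-Brown \cite{HB93} and Fouvry--Kl\"uners \cite{FK07}. Character sums of this kind are applied to Serre's problem in \cite{LRS22,KPSS25,CKR25}. Finally, Poitou--Tate duality matches the main terms with subordinate Brauer classes.

In \S\ref{sec:Brauer} we describe Brauer classes by central extensions. In \S\ref{sec:comp} we study the boundary of $X$. Theorems \ref{thm:main} and \ref{thm:total} are proved in \S\ref{sec:main}, and the examples are in \S\ref{sec:examples}.

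\subsection{Notation and conventions}
We write $\Ad$ for the adeles of $k$, and $q_v$, $\pi_v$ for the residue cardinality and a uniformiser at a finite place $v$. For a finite set of places $T$ put $k_T=\prod_{v\in T}k_v$ and $\inv_T=\sum_{v\in T}\inv_v$. Let $\ee(x)=\exp(2\pi ix)$. The value of a Galois character $\psi$ on the Artin symbol of an ideal $\fn$ is written $\psi(\fn)$. Signs are chosen so that, for $\psi$ unramified, the cup product of $\psi$ with a uniformiser has residue $\psi$, and over a local field has invariant $\psi(\mathrm{Frob})$. Hecke characters are unitary and trivial on the diagonal $\RR_{>0}$. A Hecke character of a product of fields is a tuple of Hecke characters.

Let $G^{sc}$ be the simply connected cover of the derived group of $G$. We write $\Br_eG$ for the group of \emph{all} classes vanishing at the identity $e$, algebraic or not. Translating by a point of $G(k)_\br$, we assume in the proofs that $\br\subset\Br_eG$.

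\section{Brauer groups}\label{sec:Brauer}

\subsection{Central extensions}
For a finite Galois module $A$, let $\Ex(A)$ be the group of central extensions of $A$ by $\Gm$ over $k$. If $N$ is twice the exponent of $A$, then the $N$th power map on such an extension is a homomorphism, and its kernel is a central extension of $A$ by $\mu_N$. Hence $\Ex(A)$ is torsion.

For $b\in\Ex(A)$ and a field $k'\supset k$, denote the connecting map $\HH^1(k',A)\to\Br k'$ by $\tau\mapsto b(\tau)$. It is additive in $b$. By a result of Zarhin (see \cite[\S2]{PR11}),
\begin{equation}\label{eq:quad}
b(\tau+\tau')=b(\tau)+b(\tau')+\langle\tau,\tau'\rangle_b .
\end{equation}
Here $\langle\,,\rangle_b$ is the cup product for the commutator pairing $\beta_b:A\times A\to\Gm$, taken with the appropriate sign. It is symmetric, because $\beta_b$ is alternating. The commutative extensions form the subgroup $\HH^1(k,\widehat A)$, where $\widehat A$ is the Cartier dual, and their connecting maps are cup products.

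An isogeny $\widetilde G\to G$ of connected groups with kernel $F$ gives homomorphisms $\delta:G(k')\to\HH^1(k',F)$. It also gives a homomorphism $\Ex(F)\to\Br_eG$, under which the value of $b$ at $g$ is $b(\delta g)$.

\begin{lemma}\label{lem:lift}
Every finite subgroup of $\Br_eG$ is the image of a finite subgroup of $\Ex(F)$, for a suitable isogeny.
\end{lemma}
\begin{proof}
Lift the classes to $\HH^2(G,\mu_N)$ for some $N$. Let $Z$ be the connected centre, and let $F_j$ be the kernel of the isogeny $G^{sc}\times Z\to G$, $(g,z)\mapsto gz^j$. Over $\bar k$, the limit of these covers has trivial $\HH^1$ and $\HH^2$ with coefficients in $\mu_N$. Indeed, $G^{sc}(\mathbb C)$ is $2$-connected, and the $N$th power map kills the higher cohomology of a torus. The Hochschild--Serre spectral sequence gives
$$\HH^2(G,\mu_N)=\varinjlim_j\HH^2(F_j\rtimes\Gal(\bar k/k),\mu_N).$$
A class vanishing at $e$ thus gives a group extension which splits over $\Gal(\bar k/k)$, that is, a central extension of $F_j$ by $\mu_N$ with a compatible Galois action. Its pull-back along the section defined by a cocycle is, up to sign, the coboundary of that cocycle. So each class lifts to $\Ex(F_j)$ for a common $j$, and the lifts generate a finite group.
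\end{proof}

We fix such an isogeny for $\br$, and from now on regard $\br$ as a subgroup of $\Ex(F)$. Let $n$ be the exponent of $F$.

\subsection{Residues}
Let $k_\alpha$ be the field of constants of $D_\alpha$. The completion of $k(X)$ at $D_\alpha$ contains $k_\alpha$; let $\varpi$ be a uniformiser. Over this completion the class of the torsor $\widetilde G\to G$ has the form
\begin{equation}\label{eq:monodromy}
\tau^{\mathrm{nr}}+\iota_\alpha(\varpi),
\end{equation}
where $\tau^{\mathrm{nr}}$ is unramified and $\iota_\alpha:\mu_n\to F$ is the $k_\alpha$-homomorphism obtained by restricting to inertia. Here $\varpi$ is viewed as a Kummer class. Put $P_\alpha=\mathrm R_{k_\alpha/k}\mu_n$. The map $\iota_\alpha$ induces a $k$-homomorphism $\iota:P_\alpha\to F$, whose image $F_\alpha$ is generated by the conjugates of $\iota_\alpha(\mu_n)$.

Let $b\in\Ex(F)$, and identify $\widehat{\mu_n}$ with $\frac1n\ZZ/\ZZ$. The extension $\iota_\alpha^*b$ is commutative, since $\mu_n$ is cyclic. Let $\psi\in\HH^1(k_\alpha,\frac1n\ZZ/\ZZ)$ be its class. Let $\phi:F\to\frac1n\ZZ/\ZZ$ be the $k_\alpha$-homomorphism $x\mapsto\beta_b(x,\iota_\alpha(\cdot))$. Then $\phi\circ\iota_\alpha=0$. Over any field containing $k_\alpha$, equation \eqref{eq:quad} gives
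\begin{equation}\label{eq:derivative}
b(\tau+\iota_\alpha(t))=b(\tau)+(\psi+\phi(\tau))\cup t.
\end{equation}

\begin{lemma}\label{lem:residue}
\begin{enumerate}
\item Over $\bar k$, the normalisation of $X$ in $\widetilde G$ has exactly one prime divisor above each boundary component. Moreover $\sum_{\alpha\in\A}F_\alpha=F$.
\item We have $\partial_\alpha b=\psi+\phi(\tau^{\mathrm{nr}})$. This vanishes over $\bar k$ if and only if $\phi=0$. It vanishes if and only if $\phi=0$ and $\psi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The connected group $\widetilde G$ acts on the normalisation, so it preserves each boundary divisor. Its subgroup $F$ is transitive on the divisors above a given one, so there is only one. By purity, $\widetilde G/\sum F_\alpha\to G$ extends to an \'etale cover of $X$. This has degree one, as $X_{\bar k}$ is rational and hence simply connected.

The formula in (2) follows from \eqref{eq:monodromy} and \eqref{eq:derivative}. By (1), the geometric decomposition group at $D_\alpha$ is all of $F$. Since $\phi\circ\iota_\alpha=0$, the character $\phi(\tau^{\mathrm{nr}})$ is therefore geometrically non-trivial when $\phi\ne0$.
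\end{proof}

Thus $\phi$ and $\psi$ depend only on $r=\partial_\alpha b$, and do so additively. We write
$$r(\tau)=\psi_r+\phi_r(\tau),\qquad \R_\alpha=\partial_\alpha\br,\qquad\rho_\alpha=1/|\R_\alpha|.$$
For $\tau\in\HH^1(k,F)$, the class $r(\tau)$ is a Galois character of $k_\alpha$ of order dividing $n$.

\subsection{The thin set}
Fix a finite set $S_0$ of places, containing the infinite ones, outside which $F$, the fields $k_\alpha$ and the characters $\psi_r$ with $r\in\R_\alpha$ are unramified.

\begin{definition}\label{def:generic}
A class $\tau\in\HH^1(k,F)$ is \emph{generic} if $\phi_r(\tau)$ ramifies above some place outside $S_0$, for every $\alpha\in\A$ and every $r\in\R_\alpha$ with $\phi_r\neq0$. Let $\Omega$ be the set of $\gamma\in G(k)$ for which $\delta\gamma$ is not generic.
\end{definition}

The definition ensures that
\begin{equation}\label{eq:generic}
r(\tau)\neq0\quad\text{if $\tau$ is generic and }0\ne r\in\R_\alpha .
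\end{equation}
For a submodule $F'\subset F$, let $\Omega_{F'}$ be the set of $\gamma\in G(k)$ whose class in $\HH^1(k,F/F')$ is unramified outside $S_0$. There are finitely many such classes, so $\Omega_{F'}$ is a finite union of cosets of the image of $(\widetilde G/F')(k)$. Also $\Omega_{F'}\cap\Omega_{F''}=\Omega_{F'\cap F''}$. The set $\Omega$ is the union of the $\Omega_{F'}$, where $F'$ runs over the largest Galois submodules of the groups $\ker\phi_r$ with $\phi_r\ne0$. Hence $\Omega$ is thin. By Lemma \ref{lem:residue} it is empty if $\br$ is algebraic.

Pulling $\br$ back to a larger isogeny changes neither $\psi_r$ nor $\phi_r(\delta\gamma)$, as characters with values in $\QQ/\ZZ$. So we may enlarge the isogeny while keeping $S_0$, $\Omega$ and \eqref{eq:generic}.

\subsection{A descent criterion}
The next result will be used to compute the leading constant.

\begin{proposition}\label{prop:descent}
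Let $P=\prod_{\alpha\in\A}P_\alpha$ and let $E$ be the kernel of the surjection $\iota:P\to F$. Let $c\in\Ex(P)$ satisfy $\beta_c(E,P)=1$. Suppose that $\sum_v\inv_vc(x_v)=0$ for every $(x_v)$ in the restricted product $\prod'_v\HH^1(k_v,P)$ such that $(\iota x_v)$ comes from $\HH^1(k,F)$. Then $c\in\iota^*\Ex(F)$.
\end{proposition}
\begin{proof}
Represent $c$ by an extension $\mathcal E$ of $P$ by $\mu_N$. The preimage $\mathcal Z$ of $E$ is central in $\mathcal E$. It suffices to extend $\mu_N\subset\Gm$ to a $k$-homomorphism $\mathcal Z\to\Gm$, since we may then push out $1\to\mathcal Z\to\mathcal E\to F\to1$.

By Poitou--Tate duality \cite[(8.6.10)]{NSW08}, for a finite module $A$ the cokernel of $\HH^2(k,A)\to\bigoplus_v\HH^2(k_v,A)$ is functorially dual to $\HH^0(k,\widehat A)$. So we must prove the following. If the image of $(y_v)\in\bigoplus_v\HH^2(k_v,\mu_N)$ in $\bigoplus_v\HH^2(k_v,\mathcal Z)$ comes from some $z\in\HH^2(k,\mathcal Z)$, then $\sum_v\inv_vy_v=0$.

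The image $\bar z\in\HH^2(k,E)$ is locally trivial. It therefore dies in $\HH^2(k,P)=\prod_\alpha\Br(k_\alpha)[n]$, and is the coboundary of some $\tau\in\HH^1(k,F)$. Local triviality also gives $x_v\in\HH^1(k_v,P)$ with $\iota x_v=\tau$. We can take $x_v$ unramified for almost all $v$, as unramified $\HH^1$ is right exact.

Let $\Delta\tau\in\HH^2(k,\mathcal Z)$ be the coboundary of $\tau$ for $\mathcal E\to F$. It lifts $\bar z$, so $z-\Delta\tau$ comes from some $y\in\HH^2(k,\mu_N)$. At $v$, the class $\Delta\tau$ is the image of $c(x_v)$. Hence $y_v-y-c(x_v)$ dies in $\HH^2(k_v,\mathcal Z)$. It thus equals $c(x'_v)$ for some $x_v'$ coming from $\HH^1(k_v,E)$, which we can take to be zero for almost all $v$. The hypothesis applies to both $(x_v)$ and $(x_v')$, and gives $\sum_v\inv_vy_v=0$.
\end{proof}

\section{Equivariant compactifications}\label{sec:comp}

\subsection{Divisors}
We include a proof of the following standard facts.

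\begin{lemma}\label{lem:cone}
The $D_\alpha$ freely generate a subgroup of index $|\Pic G|$ in $\Pic X$, and they generate the effective cone. We have $-K_X=\sum d_\alpha D_\alpha$ with $d_\alpha\ge1$.
\end{lemma}
\begin{proof}
The first claim holds because $k[G]^*=k^*$. A multiple of any effective divisor has the form $\mathrm{div}f+\sum c_\alpha D_\alpha$ with $0\ne f\in k[G]$. For the second claim it is therefore enough to show that the space $I=\{f\in k[G]:\mathrm{ord}_{D_\alpha}f>0\}$ is zero. It is stable under $G\times G$ and under products. If it were non-zero, it would contain all matrix coefficients of some non-zero $k$-representation. It would then contain the determinant of that representation, which is $1$; this is absurd.

Finally, the wedge product of a basis of the vector fields given by the left action has no zero on $G$. It vanishes along each $D_\alpha$, since these fields are tangent to $D_\alpha$.
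\end{proof}

\subsection{Heights and local volumes}
Put $H=H_L^{a(L)}$ and $\ell_\alpha=a(L)l_\alpha$. Then $\ell_\alpha\ge d_\alpha$, with equality exactly on $\A(L)$. The divisor $\sum\ell_\alpha D_\alpha$ and the metric define local heights $H_v$ on $G(k_v)$, and so extend $H=\prod H_v$ to $G(\Ad)$. The ratio $H_v(xgy)/H_v(g)$ extends continuously to $g\in X(k_v)$. Hence it tends to $1$ as $x,y\to e$, uniformly in $g$.

Choose a finite set of places $S\supset S_0$ and dense open subsets $D_\alpha^\circ\subset D_\alpha$. We shall enlarge $S$ and shrink the $D^\circ_\alpha$ finitely many times. For $v\notin S$ we may assume that all our data have good reduction, that $v\nmid n$, and that $H_v$ is given by intersection multiplicities. Thus $H_v$ is bi-invariant under $\K_v=G(\OO_v)$. Write the Tamagawa measure of $G(\Ad)$ as $\prod\mathrm dg_v$, with $\vol\K_v=1$ for $v\notin S$.

By a \emph{split prime} we mean a prime $\fp$ of some $k_\alpha$, with $\alpha\in\A(L)$, which has degree one over a place $v\notin S$. It gives an embedding $k_\alpha\subset k_v$ and a geometrically irreducible component of $D_\alpha$ modulo $v$. Let $A_\fp^\circ$ be the set of $g\in G(k_v)$ which meet this component transversally at a point of $D_\alpha^\circ$. Put
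$$A_\fp=\K_vA^\circ_\fp\K_v,\qquad E_v=G(k_v)\setminus\Big(\K_v\sqcup\bigsqcup_{\fp\mid v}A_\fp\Big).$$

Call an almost $k$-simple factor $G_i$ of $G^{sc}$ \emph{active at $\alpha$} if some regular function on its adjoint group $G_i^{ad}$, pulled back to $G$, has a pole along $D_\alpha$. Let $G_L\subset G$ be generated by the connected centre and the factors which are active at some $\alpha\in\A(L)$. If $\A(L)=\A$ then $G_L=G$, because $X$ is complete.

\begin{lemma}\label{lem:local}
There is $\eps_0>0$ such that the following hold, where $\fp\mid v$ denotes a split prime of $k_\alpha$.
\begin{enumerate}
\item We have $q_v^{1-d_\alpha}\vol A_\fp=1+O(q_v^{-1/2})\in[\frac12,2]$. For $g\in A_\fp$ we have $H_v(g)=q_v^{d_\alpha}$, and $\delta g-\iota_\alpha(\pi_v)$ is unramified.
\item For $v\notin S$ we have $H_v\ge q_v$ on $E_v$ and $\int_{E_v}H_v^{\eps_0-1}\,\mathrm dg_v\ll q_v^{-1-\eps_0}$. For $v\in S$ we have $H_v\gg1$, and $H_v^{\eps_0-1}$ is integrable.
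\item We have $A_\fp\subset G_L(k_v)\K_v$. If $G_i$ is active at $\alpha$, then no element of $A_\fp$ maps into $G_i^{ad}(\OO_v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pass to an equivariant log resolution of the boundary. Since $X$ is smooth, the new divisors have $\ell_\alpha>d_\alpha$, so $\A(L)$ does not change. In local coordinates $x_i$ for the geometric boundary components, the measure has density $\prod|x_i|_v^{-d_i}$ and $H_v=\prod|x_i|_v^{-\ell_i}$, up to bounded factors (cf.~\cite{CLT10}). For $v\notin S$ these factors are $1+O(q_v^{-1})$ and $1$ respectively. This proves the claims for $v\in S$. With the Lang--Weil estimate it also gives the volume of $A_\fp$, which lies between $A_\fp^\circ$ and the set of all transversal points for that component.

The points which meet the boundary with multiplicities $(e_i)$ contribute
$$\ll\prod_iq_v^{e_i(d_i-1-(1-\eps_0)\ell_i)}$$
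to the integral in (2). For small $\eps_0$ the sum of these terms is $O(q_v^{-1-\eps_0})$, apart from those with $\sum e_i=1$ and $\ell_i=d_i$. In that case a point of $E_v$ reduces outside $D_\alpha^\circ$, which saves a further factor $q_v$.

The other claims need only be checked on $A_\fp^\circ$. The claim on $\delta g$ follows by spreading out \eqref{eq:monodromy}. If $G_i$ is active at $\alpha$, we remove from $D_\alpha^\circ$ the zeros of a function which has a pole there. If it is not, then $g\in A_\fp^\circ$ has integral image in $G_i^{ad}$. Now $G/G_L$ is finite over a product of such groups $G_i^{ad}$. So $g$ has integral image in $G/G_L$, and this image lifts to $\K_v$ by Lang's theorem.
\end{proof}

\subsection{Automorphic characters}
Put $k_L=\prod_{\alpha\in\A(L)}k_\alpha$. For a finite set $T\supset S$, let $\fX_T$ be the group of unitary characters of $G_L(\Ad)$ which are trivial on $G_L(k)$, on the image of $G_L^{sc}(\Ad)$, and on $G_L(\OO_v)$ for $v\notin T$.

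\begin{lemma}\label{lem:Hecke}
There is a homomorphism $\chi\mapsto\chi^\flat=(\chi_\alpha)$ from $\fX_T$ to the Hecke characters of $k_L$ unramified outside $T$, such that $\chi(g)=\chi^\flat(\fp)$ for $v\notin T$ and $g\in G_L(k_v)\cap A_\fp$. If $\A(L)=\A$, then the group
$$\fX_T'=\{\chi\in\fX_T:(\chi^\flat)^n=1\}$$
is finite.
\end{lemma}
\begin{proof}
Choose a $z$-extension $G^\sharp\to G$. Its kernel $Z$ is a central quasi-trivial torus, and its derived group is $G^{sc}$. Let $G_L^\sharp$ be the preimage of $G_L$. The map from $Y_L=G_L^\sharp/G_L^{sc}$ to $Y=G^\sharp/G^{sc}$ is an isogeny of tori.

By Hilbert's Theorem 90 there is a rational section of $G^\sharp\to G$, which gives a rational map $X\dashrightarrow Y$. Its order along $D_\alpha$ is a cocharacter $\lambda_\alpha$ of $Y$ defined over $k_\alpha$. After shrinking $D^\circ_\alpha$ and enlarging $S$, independently of $\chi$, each $g\in A_\fp$ has a lift to $G^\sharp(k_v)$ whose image in $Y(k_v)$ has valuation $\lambda_\alpha$. Taking $g\in G_L(k_v)$, we see that $\lambda_\alpha$ is a cocharacter of $Y_L$, and that the lift maps into $\lambda_\alpha(\pi_v)Y_L(\OO_v)$.

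The map $G_L^\sharp(\Ad)\to Y_L(\Ad)$ is open. By the Hasse principle for $G_L^{sc}$, its image meets $Y_L(k)$ in the image of $G_L^\sharp(k)$. Hence $\chi$ extends to a character of $Y_L(\Ad)/Y_L(k)$, which is trivial on $Z(\Ad)$ and unramified outside $T$. Let $\chi_\alpha$ be its pull-back along the map $\mathrm R_{k_\alpha/k}\Gm\to Y_L$ induced by $\lambda_\alpha$. It has the stated values, and these determine it. It is trivial on $\RR_{>0}$, because $Y_L/Z$ is anisotropic.

Suppose that $\A(L)=\A$. A character of $G_{\bar k}$ with no zero or pole on $X_{\bar k}$ is trivial. So $Z\times\prod\mathrm R_{k_\alpha/k}\Gm\to Y$ is surjective, and has a section up to isogeny. The elements of $\fX'_T$ thus come from characters of $Y(\Ad)/Y(k)$ of bounded order which are unramified outside $T$. There are finitely many of these.
\end{proof}

\section{Zero-loci of Brauer group elements}\label{sec:main}

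\subsection{Set-up}
Let $\Sub$ be the group of $c\in\Br_eG$ with $\partial_\alpha c\in\R_\alpha$ for all $\alpha\in\A$. This is the subordinate Brauer group $\Sub(X,\br)$ modulo constants. It is finite, because $X_{\bar k}$ is rational. We enlarge the isogeny so that $\Sub$ also lifts to $\Ex(F)$, and then make the choices of \S\ref{sec:comp}.

We take $S$ so large that the chosen extensions are unramified outside $S$, that the $S$-integers of each $k_\alpha$ have class number one, and that
\begin{equation}\label{eq:S}
\text{a class in $\HH^1(k,F)$ trivial on $S$ and unramified elsewhere is locally trivial.}
\end{equation}
This is possible, since the classes in question form a finite group which decreases as $S$ grows.

Let $v\notin S$, let $\tau\in\HH^1(k_v,F)$, and let $b$ be one of the chosen extensions. If $\tau$ is unramified then $b(\tau)=0$. If $\tau-\iota_\alpha(\pi_v)$ is unramified for a split prime $\fp\mid v$ of $k_\alpha$, then \eqref{eq:derivative} gives
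\begin{equation}\label{eq:inv}
\inv_vb(\tau)=r(\tau)(\fp),\qquad r=\partial_\alpha b.
\end{equation}

Let $T\supset S$ be finite. Put $Q=\prod_{v\in T\setminus S}q_v$ and $P=\prod_{\alpha\in\A(L)}P_\alpha$, so that $\HH^1(k,P)=k_L^*/k_L^{*n}$. Let $\HH^1_T\subset\HH^1(k,F)$ be the group of classes unramified outside $T$. Let $P_T=\prod_{v\in T}\HH^1(k_v,P)$, and let $C_T$ be the quotient of $P_T$ by the $T$-units of $k_L$. These three groups have order $O_\eps(Q^\eps)$.

An ideal $\fn=(\fn_\alpha)$ of the $T$-integers of $k_L$ has a class $[\fn]\in C_T$, namely that of a generator. In this way the characters of $C_T$ are the Hecke characters of $k_L$ of order dividing $n$ which are unramified outside $T$. Call $\fn$ \emph{simple} if it is a product of split primes lying above distinct places. For such $\fn$ put
$$h(\fn)=\prod_\alpha(\Nm\fn_\alpha)^{d_\alpha},\qquad\nu(\fn)=\prod_{\fp\mid\fn}\vol A_\fp .$$
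Let $\inv_\fn$ be the sum of the $\inv_v$ over the places below $\fn$.

\subsection{Two estimates for character sums}
The first estimate is a form of the Selberg--Delange method.

\begin{lemma}\label{lem:SD}
Fix a Hecke character $\chi$ of $k_L$ and a finite family $(\alpha_i)$ in $\A(L)$. Let $\chi_i$ be the product of the $\alpha_i$-component of $\chi$ with a character of order dividing $n$ whose conductor has norm at most $\mathfrak q$. Suppose that the $\chi_i$ are unramified outside a finite set $T'\supset S$. Put $\mu=\sum_{\chi_i=1}\rho_{\alpha_i}$ and
$$D(s)=\sum_h\frac{a_h}{h^s}=\prod_{v\notin T'}\Big(1+\sum_i\sum_{\fp\mid v}\rho_{\alpha_i}\chi_i(\fp)\frac{\nu(\fp)}{h(\fp)^s}\Big),$$
where $\fp$ runs over split primes of $k_{\alpha_i}$. Let $w\in C_c^\infty(\RR_{>0})$. For $B\ge2$ and all $A,\eps>0$,
$$\sum_ha_hw(h/B)\ll\mathfrak q^\eps2^{|T'|}B\cdot\begin{cases}(\log B)^{\mu-1},&\mu>0,\\(\log B)^{-A},&\mu=0.\end{cases}$$
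The bound is uniform for $w$ with fixed support and bounded derivatives. If all the data are fixed and $\mu>0$, the sum is
$$\Big(\frac{\lim_{s\to1^+}(s-1)^\mu D(s)}{\Gamma(\mu)}\int w+o(1)\Big)B(\log B)^{\mu-1}.$$
\end{lemma}
\begin{proof}
By Lemma \ref{lem:local}, $D(s)$ is the product of $\prod_iL(1+d_{\alpha_i}(s-1),\chi_i)^{\rho_{\alpha_i}}$ and a function which is holomorphic and $O(2^{|T'|})$ on a fixed half-plane containing $1$ in its interior. Write $s=\sigma+it$ and $M=\mathfrak q(2+|t|)$. By the classical zero-free region and Siegel's theorem \cite{Mit56}, these $L$-functions have no zero with $\sigma\ge1-c_\eps M^{-\eps}$. By convexity they are $\ll M^{O(\eps)}$ there, after multiplication by $(s-1)/s$ when $\chi_i=1$.

If $\log B\ll\mathfrak q^\eps$, the trivial bound $B(\log B)^{O(1)}$ suffices. Otherwise apply Mellin inversion and move the contour to the edge of this region. If $\mu>0$, keep a Hankel loop of radius $1/\log B$ about $1$. On the edge we have $|B^s|\ll BM^{A\eps}(\log B)^{-A}$, and the Mellin transform of $w$ decays rapidly. The loop contributes $\ll\mathfrak q^{O(\eps)}2^{|T'|}B(\log B)^{\mu-1}$, and gives the main term by Hankel's formula. It remains to rescale $\eps$.
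\end{proof}

The second estimate is a bilinear bound, proved by a familiar argument (cf.~\cite[\S5]{FIMR13}).

\begin{lemma}\label{lem:bilinear}
Let $\fm$ run over a set of simple ideals of $k_{\alpha'}$. For each $\fm$ let $\chi_\fm$ be a Hecke character of $k_\alpha$ of order dividing $n$, which ramifies above $v\notin T$ exactly when $v$ lies below $\fm$. Set $\chi_\fm=0$ on the primes above these places and above $T$. Let the coefficients $u_\fn,u'_\fm$ be bounded by the divisor function. Then for $M_1\ge M_2\ge2Q$,
$$\sum_{\Nm\fn\le M_1}\sum_{\Nm\fm\le M_2}u_\fn u'_\fm\chi_\fm(\fn)\ll M_1M_2^{1-\eta_0}(\log M_1)^{C},$$
where $\eta_0>0$, $C$ and the implied constant are independent of $T$ and of the family $(\chi_\fm)$.
\end{lemma}
\begin{proof}
Call the sum $\Sigma$. H\"older's inequality with an integer exponent $j$ gives
$$|\Sigma|^j\ll M_2^{j-1+\eps}\Big|\sum_{\Nm\mathfrak l\le M_1^j}u^{*j}_{\mathfrak l}\sum_\fm z_\fm\chi_\fm(\mathfrak l)\Big|,$$
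where $|z_\fm|=1$ and $u^{*j}$ is the $j$-fold convolution. By Cauchy's inequality, the square of the double sum is
$$\ll M_1^j(\log M_1)^{O_j(1)}\sum_{\fm,\fm'}\Big|\sum_{\Nm\mathfrak l\le M_1^j}\chi_\fm\overline{\chi_{\fm'}}(\mathfrak l)\Big|.$$
The character $\chi_\fm\overline{\chi_{\fm'}}$ has modulus of norm $\ll M_2^{O(1)}$. It is non-principal unless $\fm$ and $\fm'$ lie above the same places, which happens for $O(M_2^{1+\eps})$ pairs. For the other pairs, Landau's bound for ray class characters shows that the inner sum is $\ll M_2^{O(1)}M_1^{j(1-1/[k_\alpha:\QQ])}$. For large $j$ these pairs are negligible. Hence $|\Sigma|^j\ll M_1^jM_2^{j-1/2+2\eps}(\log M_1)^{O(1)}$.
\end{proof}

\subsection{The sum over ideals}
Fix $\tau_0\in\HH^1_T$ and $x\in P_T$. For a simple ideal $\fn$ with $[\fn]=[x]$, choose a generator $t$ with image $x$ in $P_T$, and put $\tau_\fn=\tau_0+\iota(t)$. By \eqref{eq:S}, the localisations of $\tau_\fn$ do not depend on this choice. Put $\vartheta(\fn)=1$ if $\tau_\fn$ is generic and $\inv_vb(\tau_\fn)=0$ for all $b\in\br$ and $v\notin T$. Put $\vartheta(\fn)=0$ otherwise. For a Hecke character $\chi$ of $k_L$ unramified outside $T$, we study
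$$\Sigma_\chi(B)=\sum_{[\fn]=[x],\ h(\fn)\le B}\vartheta(\fn)\chi(\fn)\nu(\fn).$$

If $v$ lies below $\fn_\alpha$, the images under $\tau_\fn$ of the inertia groups above $v$ generate $F_\alpha$. Hence the genericity of $\tau_\fn$ depends only on the set of $\alpha$ with $\fn_\alpha\ne1$. Call $\fn$ \emph{full} if this set is $\A(L)$.

An \emph{index} is a pair $i=(\alpha_i,r_i)$ with $\alpha_i\in\A(L)$ and $r_i\in\R_{\alpha_i}$. Choose $b_i\in\br$ with $\partial_{\alpha_i}b_i=r_i$. Two indices $i,j$ are \emph{linked} if $\beta_{b_i}\ne\beta_{b_j}$ on $F_{\alpha_i}\times F_{\alpha_j}$. This does not depend on the choices, since $r_i$ determines $\beta_{b_i}$ on $F_{\alpha_i}\times F$.

Let $\Lambda$ be the group of $\rr=(r_\alpha)\in\prod_{\alpha\in\A(L)}\R_\alpha$ for which the indices $(\alpha,r_\alpha)$ are pairwise unlinked. It contains $\Lambda^0=\prod\R_\alpha^0$, where $\R^0_\alpha=\{r\in\R_\alpha:\phi_r(\iota P)=0\}$. Order $\A(L)$. For $\rr\in\Lambda$, with lifts $b_\alpha$, put
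\begin{equation}\label{eq:zeta}
\zeta(\rr)=\ee\Big(-\inv_T\Big(\sum_\alpha b_\alpha(\tau_0+\iota x_\alpha)+\sum_{\alpha<\alpha'}\langle\iota x_\alpha,\iota x_{\alpha'}\rangle_{b_{\alpha'}}\Big)\Big).
\end{equation}
Define a non-negative multiplicative function by $\bar\vartheta(\fp)=\rho_\alpha\sum_{r\in\R_\alpha^0}\ee(r(\tau_0)(\fp))$.

\begin{proposition}\label{prop:ideals}
\begin{enumerate}
\item We have $\Sigma_1(B)\ll_\eps Q^\eps B(\log(2+B))^{m-1}$, uniformly in $T,\tau_0,x$ and $B>0$.
\item Fix $T,\tau_0,x,\chi$. The ideals which are not full contribute $o(B(\log B)^{m-1})$ to $\Sigma_1(B)$. If $\chi^n=1$ and $\tau_\fn$ is generic for full $\fn$, then
$$\lim_{B\to\infty}\frac{\Sigma_\chi(B)}{B(\log B)^{m-1}}=\frac{\chi([x])\,\mathfrak S_T}{|C_T|\,\Gamma(m)}\sum_{\rr\in\Lambda}\zeta(\rr),$$
where
$$\mathfrak S_T=\lim_{s\to1^+}(s-1)^m\prod_{v\notin T}\Big(1+\sum_{\fp\mid v}\frac{\bar\vartheta(\fp)\nu(\fp)}{h(\fp)^s}\Big)>0.$$
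In all other cases the limit is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 0: Smoothing.} It suffices to prove the analogous statements with a weight $w(h(\fn)/B)$, where $0\le w\in C_c^\infty(\RR_{>0})$ and the main term is multiplied by $\int w$. Part (1) then follows by dyadic summation. Part (2) follows by approximating the cut-off, the errors being controlled by the case $\chi=1$.

Put $\LL=\log B$. The sum is trivially $\ll B\LL^{O(1)}$. So we may assume that $B$ is large and that $Q\le\LL^{A_0}$, with $A_0$ depending on $\eps$.

\textbf{Step 1: Expansion.} Suppose that $\tau_\fn$ is generic. Apply \eqref{eq:inv} and orthogonality in $\R_\alpha$ at each prime of $\fn$. With $\omega$ the number of prime factors, this gives
\begin{equation}\label{eq:expand}
\vartheta(\fn)=\prod_\alpha\rho_\alpha^{\omega(\fn_\alpha)}\sum_{(\fn_i)}\ee(\Phi),\qquad\Phi=\sum_ir_i(\tau_\fn)(\fn_i)=\sum_i\inv_{\fn_i}b_i(\tau_\fn).
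\end{equation}
The sum runs over all factorisations $\fn_\alpha=\prod_{\alpha_i=\alpha}\fn_i$.

Fix the classes $[\fn_i]$; there are $O(Q^\eps)$ choices. Choose representatives $x_i$ with sum $x$, and generators $t_i$ of the $\fn_i$ with images $x_i$. Put $\tau_i=\iota(t_i)$. At a place below $\fn_i$ only $\tau_i$ can ramify, so \eqref{eq:quad} gives
$$\inv_{\fn_i}b_i(\tau_\fn)=\inv_{\fn_i}\Big(b_i(\tau_0+\tau_i)+\sum_{j\ne i}\langle\tau_i,\tau_j\rangle_{b_i}\Big).$$
Order the indices, and apply the reciprocity law to $b_i(\tau_0+\tau_i)$ and to $\langle\tau_i,\tau_j\rangle_{b_j}$. We obtain
\begin{equation}\label{eq:Phi}
\Phi=-\inv_T\Big(\sum_ib_i(\tau_0+\tau_i)+\sum_{i<j}\langle\tau_i,\tau_j\rangle_{b_j}\Big)+\sum_{i<j}[\fn_i,\fn_j],
\end{equation}
where
$$[\fn_i,\fn_j]=\inv_{\fn_i}\langle\tau_i,\tau_j\rangle_{b_i-b_j}=\phi_{ij}(\tau_j)(\fn_i),\qquad\phi_{ij}=\phi_{\partial_{\alpha_i}(b_i-b_j)}.$$
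The first term of \eqref{eq:Phi} is constant once the classes are fixed. By reciprocity, so is $[\fn_i,\fn_j]-[\fn_j,\fn_i]$. In particular $[\fn_i,\fn_j]$ is constant if either ideal is trivial. If $i,j$ are unlinked, then $[\fn_i,\fn_j]=0$. If they are linked, then $\phi_{ij}(F_{\alpha_j})\ne0$, so $\phi_{ij}(\tau_j)$ ramifies above $v\notin T$ exactly when $v$ lies below $\fn_j$.

The same calculation, with one index for each $\alpha$, shows that
\begin{equation}\label{eq:zeta2}
\zeta(\rr)=\ee\Big(\sum_\alpha r_\alpha(\tau_\fn)(\fn_\alpha)\Big)\qquad\text{for $\rr\in\Lambda$ and }[\fn]=[x].
\end{equation}
Each class contains simple ideals, so $\zeta$ is a character of $\Lambda$.

\textbf{Step 2: The error terms.} Insert \eqref{eq:expand} and split the sum according to $\VV=\{i:\fn_i\ne1\}$. Only those $\VV$ for which $\tau_\fn$ is generic occur. Call $\VV$ \emph{principal} if it contains an index above every $\alpha$, and there is $\rr\in\Lambda$ with $r_i-r_{\alpha_i}\in\R^0_{\alpha_i}$ for all $i\in\VV$. We claim that every other $\VV$ contributes $O(Q^\eps B\LL^{m-1-\eta})$, for a small fixed $\eta>0$.

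Put $z=\exp(\LL^\eta)$. Using a smooth partition of unity in each variable, we may suppose that $\Nm\fn_i\ge z$ for $i$ in a subset $\UU\subset\VV$, and that $\Nm\fn_i\le2z$ otherwise. We shall use the following remark twice.
\begin{itemize}
\item[$(*)$] Let $i\in\UU$. Suppose that, with the other variables fixed, the sum over $\fn_i$ is a sum of a non-trivial character of conductor $\LL^{O(1)}$ against our weights. Then Lemma \ref{lem:SD} saves any power of $\log z$. Here $T'$ consists of $T$ and the places below the other variables, and summing over those variables costs $\LL^{O(1)}$. The total is $O(B\LL^{-A})$ for every $A$.
\end{itemize}

\emph{Case A: $\UU$ has at most one index above each $\alpha$, and none above some $\alpha$.} The variables outside $\UU$ have total height at most $B^{1/2}$, so the sum is empty if $\UU=\emptyset$. Otherwise take absolute values and apply Lemma \ref{lem:SD} to the variables in $\UU$. The remaining variables cost $(\log z)^{O(1)}$. The total is $\ll B\LL^{m-1-\min\rho_\alpha+O(\eta)}$, which suffices for small $\eta$.

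\emph{Case B: some $i\in\UU$ is linked with an index in $\VV$.} Fix all the classes, and put $y=\LL^{A_1}$ with $A_1$ large. First consider the part in which $\Nm\fn_j>y$ for some $j$ linked with $i$, and split it according to the first such $j$. Fix the variables other than $\fn_i,\fn_j$, and put these two in dyadic ranges. Separate them in $w$ by Mellin inversion. Lemma \ref{lem:bilinear} applies to $[\fn_i,\fn_j]$ or to $[\fn_j,\fn_i]$, according to which range is longer. This part is therefore $\ll B\LL^{O(1)}y^{-\eta_0}$, which suffices for large $A_1$.

In the remaining part, all variables linked with $i$ have norm at most $y$. As a function of $\fn_i$, the phase $\Phi$ is a constant plus the character $\sum_{j\ne i}\phi_{ij}(\tau_j)$. This character has conductor $\LL^{O(1)}$. It ramifies outside $T$, because the $\fn_j$ lie above disjoint sets of places. So it stays non-trivial after multiplication by $\chi$ and by the characters of $C_T$ which detect $[\fn_i]$. Now apply $(*)$.

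\emph{Case C: Case B does not hold, and $\UU$ contains two indices $i,i'$ above the same $\alpha$.} Put $r=r_{i'}-r_i\ne0$. Both indices are unlinked with each $j\in\VV$, so $\phi_r(F_{\alpha_j})=0$ for all $j\in\VV$. Hence $\psi=r(\tau_\fn)$ does not depend on the variables, and is unramified outside $T$. It is non-zero by \eqref{eq:generic}.

Fix the variables other than $\fn_i,\fn_{i'}$. This fixes the class of $\fn_i\fn_{i'}$. By \eqref{eq:expand},
$$\Phi(\fn_i,\fn_{i'})=\Phi(\fn_i\fn_{i'},1)+\psi(\fn_{i'}),$$
and the first term on the right is constant by \eqref{eq:Phi}. Detect the class of $\fn_i\fn_{i'}$ by characters of $C_T$. In each resulting sum, the characters attached to $\fn_i$ and $\fn_{i'}$ differ by $\psi$. So one of them is non-trivial, and $(*)$ applies.

If none of the three cases holds, then $\UU=\{(\alpha,r_\alpha)\}$ for some $\rr\in\Lambda$, and each $i\in\VV$ is unlinked with all of $\UU$. This forces $r_i-r_{\alpha_i}\in\R_{\alpha_i}^0$, so $\VV$ is principal. The claim follows. In particular the ideals which are not full are negligible, and we may assume that $\tau_\fn$ is generic for full $\fn$.

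\textbf{Step 3: The main terms.} A principal $\VV$ determines $\rr$ modulo $\Lambda^0$. For $r\in\R_\alpha^0$ we have $r(\tau_\fn)=r(\tau_0)$. By \eqref{eq:zeta2}, the principal sets therefore contribute
$$\sum_{\rr\in\Lambda/\Lambda^0}\frac{\zeta(\rr)}{|C_T|}\sum_{\chi'\in C_T^\wedge}\overline{\chi'}([x])\sum_{\fn\text{ full}}(\chi\chi')(\fn)\bar\vartheta(\fn)\nu(\fn)w(h(\fn)/B),$$
where $\rr$ runs over coset representatives and $C_T^\wedge$ is the character group. By \eqref{eq:generic}, the characters $r(\tau_0)$ with $r\in\R_\alpha^0$ are distinct. Remove the condition that $\fn$ is full by inclusion--exclusion, and apply Lemma \ref{lem:SD}. We always have $\mu\le m$, which proves (1).

Equality $\mu=m$ holds only for the unrestricted sum, and only when $\chi\chi'=\ee(-\rr^0(\tau_0))$ for some $\rr^0\in\Lambda^0$. This requires $\chi^n=1$. In that case each $\rr^0$ arises from exactly one $\chi'$. For this $\chi'$ we have $\chi\chi'\bar\vartheta=\bar\vartheta$ and $\overline{\chi'}([x])=\chi([x])\zeta(\rr^0)$. This gives the limit in (2). Finally $\mathfrak S_T>0$, because non-trivial Hecke $L$-functions do not vanish at $1$.
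\end{proof}

\subsection{The spectral decomposition}
The space $G(k)\backslash G(\Ad)$ has finite volume. Let $R$ be the right regular representation on its $L^2$-space, and let $\Pi$ be the projection onto the vectors fixed by $G_L^{sc}(\Ad)$. Put $\K^T=\prod_{v\notin T}\K_v$.

We use the following mixing theorem \cite[Cor.~1.12]{GMO08}. If $G_i$ is simply connected and almost $k$-simple, then the matrix coefficients of functions of mean zero in $L^2(G_i(k)\backslash G_i(\Ad))$ tend to zero at infinity in $G_i(\Ad)$.

\begin{lemma}\label{lem:mixing}
Let $\varphi\in L^2(G(k)\backslash G(\Ad))$ be $\K^T$-invariant.
\begin{enumerate}
\item There is an orthogonal decomposition $\Pi\varphi=\sum_{\chi\in\fX_T}\varphi_\chi$, where $G_L(\Ad)$ acts on $\varphi_\chi$ by $\chi$. The eigenspaces are stable under $G(\Ad)$.
\item Put $\Theta(g)=(R(g)\varphi,\varphi)$ and $\Theta_\chi(g)=(R(g)\varphi_\chi,\varphi_\chi)$. Given $\eps>0$, there is a finite set $T'\supset T$ with the following property. Suppose that for each $\alpha\in\A(L)$ there are $v\notin T'$ and a split prime $\fp\mid v$ of $k_\alpha$ with $g_v\in A_\fp$. Then $|\Theta(g)-\sum_\chi\Theta_\chi(g)|\le\eps$.
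\end{enumerate}
\end{lemma}
\begin{proof}
The commutator map $G\times G_L\to G_L$ lifts to $G_L^{sc}$. So on the image of $\Pi$, the action of $G_L(\Ad)$ commutes with that of $G(\Ad)$, and $G_L(k)$ acts trivially. The quotient of $G_L(\Ad)$ by the closure of $G_L(k)G_L^{sc}(\Ad)$ is abelian and has finite volume, so it is compact. This proves (1).

The vector $\varphi-\Pi\varphi$ is a finite sum of $\K^T$-invariant vectors $f$ in mutually orthogonal subrepresentations, where each $f$ is orthogonal to the $G_i(\Ad)$-invariants for some factor $G_i$ of $G_L^{sc}$. For almost all $x$, the function $y\mapsto f(yx)$ on $G_i(k)\backslash G_i(\Ad)$ has mean zero. Apply the mixing theorem to it and integrate over $x$. By dominated convergence, $(R(y)f,f)\to0$ as $y\to\infty$ in $G_i(\Ad)$.

Let $G_i$ be active at $\alpha$, and let $g_v\in A_\fp$ with $\fp$ a prime of $k_\alpha$. Then $R(g)f$ is fixed by $\K'=g_vG_i(\OO_v)g_v^{-1}$. With the probability measure on $\K'$, it follows that
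$$|(R(g)f,f)|^2\le\|f\|^2\int_{\K'}(R(y)f,f)\,\mathrm dy.$$
By Lemma \ref{lem:local}(3) and the Cartan decomposition of $G_i^{ad}(k_v)$, the reduction of $G_i(\OO_v)\cap g_v^{-1}G_i(\OO_v)g_v$ lies in a proper parabolic subgroup. So $\K'\cap G_i(\OO_v)$ has index at least $q_v$ in $\K'$. The elements of $G_i(k_v)\setminus G_i(\OO_v)$ leave every compact subset of $G_i(\Ad)$ as $q_v\to\infty$. Hence the integral tends to zero as $q_v\to\infty$, uniformly in $g$.
\end{proof}

\subsection{The asymptotic formula}\label{sec:asymptotic}
Let $N^\circ(B)$ count the $\gamma\in G(k)_\br\setminus\Omega$ with $H(\gamma)\le B$. We show that $N^\circ(B)/B(\log B)^{m-1}$ has a finite limit $c$. Let $f_T$ be the indicator function of the set of $g\in G(\Ad)$ with $g_v\notin E_v$ for all $v\notin T$. Let $N_T(B)$ count the points as above which also satisfy $f_T(\gamma)=1$.

\textbf{Step 1: An invariant extension.} For $g\in G(\Ad)$, put $\theta_T(g)=1$ if there is a generic $\tau\in\HH^1(k,F)$ such that
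\begin{itemize}
\item $b(\tau)=0$ for all $b\in\br$;
\item $\tau-\delta g_v$ is zero for $v\in T$ and unramified for $v\notin T$.
\end{itemize}
Otherwise put $\theta_T(g)=0$. By \eqref{eq:S}, the second condition determines the localisations of $\tau$. So $\theta_T$ restricts on $G(k)$ to the indicator function of $G(k)_\br\setminus\Omega$. It is bi-invariant under $\K^T$ and under the open subgroup $\ker\delta\subset G(k_T)$.

Let $u_T\ge0$ be a continuous function on $G(k_T)$ with integral $1$, with $u_T(e)>0$, and with small support. Put $u=u_T\otimes1_{\K^T}$ and $\varphi(x)=\sum_{\gamma\in G(k)}u(\gamma x)$. Let $\Theta$ be as in Lemma \ref{lem:mixing}. For measurable $f\ge0$, unfolding gives
\begin{equation}\label{eq:unfold}
\int_{G(\Ad)}f\Theta\,\mathrm dg=\sum_{\gamma\in G(k)}\iint u(x)u(y)f(x^{-1}\gamma y)\,\mathrm dx\,\mathrm dy.
\end{equation}
Put $V(\Psi,B)=\int_{H(g)\le B}\theta_Tf_T\Psi\,\mathrm dg$. Given $\eps>0$, if the support of $u_T$ is small enough then
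\begin{equation}\label{eq:sandwich}
N_T(B/(1+\eps))\le V(\Theta,B)\le N_T((1+\eps)B).
\end{equation}

An element $g$ with $f_T(g)=1$ determines a simple ideal $\fn$, the product of the $\fp$ with $v\notin T$ and $g_v\in A_\fp$. Let $x\in P_T$ represent $[\fn]$. By Lemma \ref{lem:local}(1), we have $\theta_T(g)=1$ if and only if $g_T$ lies in $G(k_T)_\br=\prod_{v\in T}G(k_v)_\br$, there is $\tau_0\in\HH^1_T$ with
\begin{equation}\label{eq:match}
\tau_0+\iota x=\delta g_T\quad\text{at the places of }T,
\end{equation}
and $\vartheta(\fn)=1$ for the pair $(\tau_0,x)$.

\textbf{Step 2: The sets $E_v$.} Apply \eqref{eq:unfold} with a fixed $u$ chosen for the set $S$. Since $\Theta$ is bounded,
$$N^\circ(B)-N_T(B)\ll\int_{H(g)\le2B}\theta_S(1-f_T)\,\mathrm dg.$$
Split the integral according to $T'=S\cup\{v:g_v\in E_v\}$, which is not contained in $T$, and fix $g_{T'}$. Let $\tau$ be as in the definition of $\theta_S(g)$, and let $t$ generate the ideal of $g$ outside $T'$. Then $\tau-\iota(t)\in\HH^1_{T'}$. So the integral over the other places is at most the sum of $\Sigma_1(2B/H(g_{T'}))$ over $\HH^1_{T'}\times P_{T'}$.

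By Lemma \ref{lem:local}(2) we have $\prod_{v\in T'\setminus S}q_v\ll H(g_{T'})$. Proposition \ref{prop:ideals}(1) thus bounds this sum by $O(B(\log B)^{m-1}H(g_{T'})^{\eps_0-1})$. Integrating, we obtain
\begin{equation}\label{eq:tail}
0\le N^\circ(B)-N_T(B)\ll B(\log B)^{m-1}\sum_{v\notin T}q_v^{-1-\eps_0},
\end{equation}
uniformly in $T$.

\textbf{Step 3: The limit.} Fix $T$ and $u$. Proposition \ref{prop:ideals}(1) and Lemma \ref{lem:local}(2) show that $V(1,B)\ll B(\log B)^{m-1}$. They also allow us to use dominated convergence at any finite set of places.

Take $\eps$ and $T'$ as in Lemma \ref{lem:mixing}(2). The $g$ which fail the hypothesis of that statement have an ideal outside $T'$ which is not full. By Proposition \ref{prop:ideals}(2) for $T'$, they contribute $o(B(\log B)^{m-1})$ to $V(1,B)$. As $\eps$ is arbitrary, we may replace $\Theta$ by $\sum_\chi\Theta_\chi$. This series converges uniformly, since $|\Theta_\chi|\le\|\varphi_\chi\|^2$. By Lemmas \ref{lem:local}(3) and \ref{lem:Hecke},
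$$\Theta_\chi(g)=\chi^\flat(\fn)\Theta_\chi(g_T).$$

For $g_T\in G(k_T)_\br$ and $\xi=[x]\in C_T$, let $\sigma(g_T,\xi)\ge0$ be the limit of $\Sigma_1(B)/B(\log B)^{m-1}$ for a pair $(\tau_0,x)$ satisfying \eqref{eq:match}. Let it be $0$ if there is no such pair. Proposition \ref{prop:ideals}(2) shows that $V(\Theta,B)/B(\log B)^{m-1}$ tends to
\begin{equation}\label{eq:cTu}
c_{T,u}=\int_{G(k_T)_\br}\sum_{\xi\in C_T}\sigma(g_T,\xi)\sum_{\chi\in\fX'_T}\chi^\flat(\xi)\Theta_\chi(g_T)\,\frac{\mathrm dg_T}{H(g_T)}.
\end{equation}
By \eqref{eq:sandwich}, the ratio $N_T(B)/B(\log B)^{m-1}$ has a limit $c_T$, which is the limit of $c_{T,u}$ as the support of $u_T$ shrinks. By \eqref{eq:tail}, the limit $c$ exists, and $c=\lim_Tc_T=\sup_Tc_T<\infty$.

\subsection{The case of the anticanonical divisor}
Let $L=-K_X$. Then $\A(L)=\A$, $G_L=G$ and $\iota P=F$. Let $\zeta_\alpha^*$ be the residue at $1$ of the Dedekind zeta function of $k_\alpha$. Let $\zeta_{\alpha,v}$ be the product of its Euler factors above $v$ at $s=1$, with $\zeta_{\alpha,v}=1$ for infinite $v$. Define
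$$\mathsf T_T=\prod_\alpha\Big(\zeta_\alpha^*\prod_{v\in T}\zeta_{\alpha,v}^{-1}\Big)^{\rho_\alpha}\int\frac{\mathrm dg_T}{H(g_T)},$$
where the integral is over the $g_T\in G(k_T)_\br$ with $\inv_Tb(g_T)=0$ for all $b\in\Sub$.

\begin{theorem}\label{thm:constant}
As $T$ runs over the sets of places of bounded norm, $\mathsf T_T$ tends to a positive limit $\mathsf T$. The constant in Theorem \ref{thm:main} for $L=-K_X$ is
$$c=\frac{|\Sub(X,\br)/\Br k|\cdot\mathsf T}{|\Pic G|\cdot\Gamma(m)\cdot\prod_{\alpha\in\A}d_\alpha^{1/|\partial_\alpha\br|}}.$$
\end{theorem}

The number $\mathsf T$ is the Tamagawa volume of the part of the adelic zero-locus orthogonal to $\Sub(X,\br)$. So this is the formula of \cite[Thm.~4.20]{LTT20}. In view of Lemma \ref{lem:cone}, it is the value predicted by \cite[Conj.~3.8]{LRS22}.

\begin{proof}
We use two facts about a connected reductive group $G$. Its Tamagawa number is $\tau(G)=|\Pic G|/|\Sha(G)|$, by \cite[Thm.~10.1]{San81} and Weil's conjecture on Tamagawa numbers, now a theorem. Secondly, the Brauer pairing maps the algebraic part of $\Br_eG$ onto the characters of finite order of $G(\Ad)$ trivial on $G(k)G^{sc}(\Ad)$, with kernel of order $|\Sha(G)|$. This is the dual of the main exact sequence of \cite{Dem11}; for semi-simple groups see \cite[Thm.~2.9]{LTT20}. If $b_\chi$ maps to $\chi$, then
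\begin{equation}\label{eq:bchi}
\partial_\alpha b_\chi=\chi_\alpha,
\end{equation}
since by \eqref{eq:inv}, for a suitable isogeny, both sides agree at almost all split primes.

The group $\fX'_T$ is finite. If $u_T$ has small support, then $\Theta_\chi=\chi/\tau(G)$ for $\chi\in\fX'_T$. Also $\tau_\fn$ is generic for all full $\fn$, and $\mathfrak S_T$ does not depend on $\tau_0$. So \eqref{eq:cTu} becomes
\begin{equation}\label{eq:cT}
c_T=\frac{\mathfrak S_T}{\Gamma(m)\tau(G)}\int_{G(k_T)_\br}\sum_{\rr\in\Lambda}\sum_{\chi\in\fX'_T}\frac{\chi(g_T)}{|C_T|}\sum_\xi\chi^\flat(\xi)\zeta(\rr)\,\frac{\mathrm dg_T}{H(g_T)}.
\end{equation}
Here $\xi$ runs over the classes for which \eqref{eq:match} is soluble. By \eqref{eq:zeta2} and \eqref{eq:S}, the value $\zeta(\rr)$ depends only on $\rr$, $g_T$ and $\xi$.

\textbf{Step 1: Only residues of Brauer classes contribute.} Suppose that the sum over $\xi$ is non-zero for some $g_T,\rr,\chi$. Let $\iota_{\le\alpha}$ and $\iota_{<\alpha}$ be the maps $P\to F$ which use only the indicated factors. View $\chi^\flat$ in $\HH^1(k,\widehat P)$, and put
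$$c'=\chi^\flat+\sum_\alpha(\iota_{\le\alpha}^*b_\alpha-\iota_{<\alpha}^*b_\alpha)\in\Ex(P).$$
On $P_\alpha\times P_{\alpha'}$, the pairing $\beta_{c'}$ is the pull-back of $\beta_{b_{\max(\alpha,\alpha')}}$. Since $\rr\in\Lambda$, this is also the pull-back of $\beta_{b_\alpha}$. Hence $\beta_{c'}$ comes from a pairing $\beta$ on $F$, which agrees with $\beta_{b_\alpha}$ on $F_\alpha\times F$. Write $\langle\,,\rangle$ for its cup product. By \eqref{eq:zeta}, \eqref{eq:quad} and reciprocity,
$$\chi^\flat([x])\zeta(\rr)=\ee(-q(\tau_0,x)),\qquad q(\tau_0,x)=\inv_T\big(c'(x)+\langle\tau_0,\iota x\rangle\big).$$

The solutions of \eqref{eq:match} form a coset of the group $\Xi$ of pairs $(\tau_0',x')$ with $\tau_0'+\iota x'=0$ on $T$. For such a pair,
$$q(\tau_0+\tau_0',x+x')-q(\tau_0,x)-q(\tau_0',x')=-\inv_T\langle\tau_0,\tau_0'\rangle=0.$$
So $q$ is a character on $\Xi$. It must be trivial, as our sum is non-zero. Since $\inv_T\langle\tau_0',\tau_0'\rangle=0$, this says that $\inv_Tc'(x')=0$ for all $(\tau_0',x')\in\Xi$.

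Now let $(x_v)$ be as in Proposition \ref{prop:descent}. Adding a global class to $(x_v)$ does not change $\sum_v\inv_vc'(x_v)$, by \eqref{eq:quad} and reciprocity. By the class number assumption, we may thus assume that $x_v$ is unramified outside $T$. The sum is then $\inv_Tc'(x_T)=0$. Proposition \ref{prop:descent} gives $c'=\iota^*c''$ with $c''\in\Ex(F)$. Comparing commutator pairings and restrictions to $P_\alpha$, Lemma \ref{lem:residue} gives $\partial_\alpha c''=r_\alpha+\chi_\alpha$. By \eqref{eq:bchi}, $\rr$ is the tuple of residues of $c''-b_\chi\in\Sub$.

\textbf{Step 2: The remaining terms.} Conversely, let $\rr$ be the tuple of residues of some $b\in\Sub$. As $b$ lifts to $\Ex(F)$, we have $\rr\in\Lambda$. By \eqref{eq:zeta2}, \eqref{eq:inv} and reciprocity, $\zeta(\rr)=\ee(-\inv_Tb(g_T))$.

For this $\rr$ we may let $\xi$ run over all of $C_T$ in \eqref{eq:cT}. Indeed, take $g$ with component $g_T$ and ideal class $\xi$. Then \eqref{eq:match} is soluble exactly when $g$ lies in the kernel of
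$$G(\Ad)\to{\prod_v}'\HH^1(k_v,F)\Big/\Big(\HH^1(k,F)+\prod_{v\notin T}\HH^1(\OO_v,F)\Big).$$
The characters of the target pull back to elements of $\fX'_T$. So $\sum_{\chi\in\fX'_T}\chi(g)$ vanishes off this kernel.

The sum over $\xi$ now selects the $\chi$ with $\chi^\flat=1$. By \eqref{eq:bchi} and purity, these are the images of the elements of $\Br X\cap\Br_eG$, all of which are algebraic. Each such $\chi$ has $|\Sha(G)|$ preimages. Therefore
$$c_T=\frac{\mathfrak S_T}{\Gamma(m)|\Pic G|}\sum_{b\in\Sub}\int_{G(k_T)_\br}\ee(\inv_Tb(g_T))\,\frac{\mathrm dg_T}{H(g_T)}.$$
By orthogonality this is positive, as a neighbourhood of $e$ contributes.

For $r\in\R_\alpha^0$ we have $r(\tau_0)=\psi_r$, and $\sum_\fp\ee(\psi_r(\fp))/\Nm\fp$ converges if $r\ne0$. Comparing with $\prod_\alpha\zeta_{k_\alpha}(1+d_\alpha(s-1))^{\rho_\alpha}$, we find that
$$\mathfrak S_T\sim\prod_\alpha\Big(d_\alpha^{-1}\zeta^*_\alpha\prod_{v\in T}\zeta_{\alpha,v}^{-1}\Big)^{\rho_\alpha}$$
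along the sets $T$ in the statement. Since $c_T\to c$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $L$ be any big line bundle. Since $H=H_L^{a(L)}$, it remains to show that the limit $c$ of \S\ref{sec:asymptotic} is positive. By \eqref{eq:sandwich}, it suffices to find $T$ and $u$ with $c_{T,u}>0$.

Theorem \ref{thm:constant} provides a point $\gamma_0\in G(k)_\br\setminus\Omega$. Take $T$ with $\gamma_0\in\K_v$ for $v\notin T$. Let $\Pi'$ be the projection onto the vectors fixed by the common kernel of $\fX'_T$ in $G_L(\Ad)$. The sum over $\chi$ in \eqref{eq:cTu} equals $(R(g)\Pi'\varphi,\Pi'\varphi)$, for any $g$ with component $g_T$ and ideal class $\xi$.

Now $\Pi'$ is a conditional expectation. So $\Pi'\varphi\ge0$, and $\Pi'\varphi>0$ almost everywhere on the set where $\varphi>0$. Hence the sum over $\chi$ is always non-negative. It is positive when $\xi$ is trivial and $g_T$ is close to $\gamma_0$, because $\varphi(\gamma_0)=\varphi(e)>0$. For such $g_T$ and $\xi$ we may take $x=0$ and $\tau_0=\delta\gamma_0$. Then every $\tau_\fn$ is generic, and $\zeta(\rr)=1$ for all $\rr$ by \eqref{eq:zeta} and reciprocity. Thus $\sigma(g_T,\xi)>0$, and so $c_{T,u}>0$. \qed

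\subsection{Proof of Theorem \ref{thm:total}}
Let $\pi:U\to G$ be a cover as in the definition of $m^*$. Choosing a point of $U(k)_{\pi^*\br}$ as origin makes $U$ a group $G'$, and makes $\pi$ a translate of an isogeny. Let $X'$ be an equivariant resolution of the normalisation of $X$ in $G'$, and let $L'=\pi^*L$. Then $H_L\circ\pi$ is a height for $L'$, and
$$K_{X'}+a(L)L'=\pi^*(K_X+a(L)L)+\mathrm{Ram}.$$
The ramification divisor $\mathrm{Ram}$ contains all contracted divisors. So a boundary divisor has coefficient zero here exactly when it occurs in the sum $m(\pi)$. If there is no such divisor, then $a(L')<a(L)$. Otherwise $a(L')=a(L)$, the invariant $m$ of $(X',L',\pi^*\br)$ is $m(\pi)$, and its invariant $m^*$ is at most that of $(X,L,\br)$.

Apply Theorem \ref{thm:main} to a cover with $m(\pi)=m^*$. This gives
$$N(G,H_L,\br,B)\gg B^{a(L)}(\log B)^{m^*-1}.$$
It remains to show that the ratio of the two sides converges. We use induction on the least order of a kernel $F$ such that $\br$ lifts to $\Ex(F)$, for all $G,X,H_L,\br$ at once.

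Define $\Omega$ using such an $F$; it is empty if $F=0$. Theorem \ref{thm:main} deals with the points outside $\Omega$, since $m\le m^*$. By inclusion--exclusion, it suffices to treat each $\Omega_{F'}$ with $F'\subsetneq F$. This is a finite disjoint union of cosets of the image of $G'(k)$, where $G'=\widetilde G/F'$.

A coset which contributes contains some $\gamma\in G(k)_\br$. It is then $\pi(G'(k))$, where $\pi$ is the isogeny $G'\to G$ translated by $\gamma$, and all fibres of $\pi$ over it have the same number of rational points. By \eqref{eq:quad}, the class $\pi^*b$ comes from $\Ex(F')$: it is the sum of the restriction of $b$ and the class in $\HH^1(k,\widehat{F'})$ obtained from $\delta\gamma$ and $\beta_b$. So the induction hypothesis applies to $G'$. By the first paragraph, the number of points in the coset divided by $B^{a(L)}(\log B)^{m^*-1}$ converges. \qed

\section{Examples}\label{sec:examples}

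\subsection{Proof of Theorem \ref{thm:matrices}}
Take $G=\PGL_n^3$, $X=(\PP^{n^2-1})^3$ and $L=\OO(1,1,1)$. The boundary divisors are $D_i:\det g_i=0$. We have $a(L)=n^2$ and $\A(L)=\A$. The $u_i$ are classes in $\HH^1(G,\mu_2)$, and the two conics correspond to
$$b=(-u_1u_3,-u_2u_3)\qquad\text{and}\qquad b'=(u_1,u_2u_3).$$
Both zero-loci are non-empty. Both classes have a residue of order $2$ along each $D_i$, so $m=3/2$. By Lemma \ref{lem:residue}, a non-trivial cover $\pi$ ramifies along some $D_i$.

Consider $b$. If $\pi$ ramifies along two of the $D_i$, then $m(\pi)\le1$. If it ramifies only along $D_3$, say, then it is pulled back from the third factor. The residues $-u_2u_3$ and $-u_1u_3$ along $D_1$ and $D_2$ then stay non-trivial, so $m(\pi)=1$. Hence $m^*=3/2$.

For $b'$, every non-trivial cover has $m(\pi)\le2$. The double cover defined by $u_1$ kills $b'$ and is unramified along $D_2$ and $D_3$. Hence $m^*=2$. Both claims now follow from Theorem \ref{thm:total}. \qed

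\subsection{Groups of type \texorpdfstring{$D_{2r}$}{D2r}}\label{sec:D}
Let $G$ be split adjoint of type $D_{2r}$, let $X$ be its wonderful compactification, and let $L=-K_X$. The simply connected cover has kernel $F=\mu_2^2$. The groups $F_\alpha$ are generated by the classes of the $2r$ fundamental coweights. Of these groups, $r-1$ are trivial, $r-1$ equal the kernel of $\mathrm{Spin}_{4r}\to\mathrm{SO}_{4r}$, and the remaining two are the other subgroups of order $2$.

Let $b$ be the cup product of the class of the cover $\pi:\mathrm{SO}_{4r}\to G$ with the class of a half-spin cover. The pairing $\beta_b$ is non-degenerate. So by Lemma \ref{lem:residue}, $\partial_\alpha b\ne0$ exactly when $F_\alpha\neq0$. For $\br=\langle b\rangle$ this gives $m=(3r-1)/2$. On the other hand $\pi^*b=0$, so $m(\pi)=2r-2$. For $r\ge4$ we therefore have $m^*>m$, and $100\%$ of the zero-locus lies in the thin set $\Omega$.

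\end{document}
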